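\documentclass[10pt,reqno]{amsart}
\usepackage[a4paper,margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\pS}{p_{\mathrm S}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\title[Blow-up under nonnegative Ricci curvature]{Blow-up for semilinear wave equations on manifolds with nonnegative Ricci curvature up to the critical Strauss exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
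We consider the equation $u_{tt}-\Delta u=|u|^p$ on a complete noncompact Riemannian manifold of dimension $n\ge2$ with nonnegative Ricci curvature. Nothing further is assumed about the volume growth or the geometry at infinity. For every $p$ up to and including the Strauss exponent $\pS(n)$, we show that a nontrivial weak solution with finite speed of propagation blows up in finite time if its initial velocity has nonnegative integral. Without any sign condition, no such solution is global in both time directions. For small nonnegative data the lifespan obeys the Euclidean upper bounds, in particular $\exp(C\eps^{-p(p-1)})$ at the critical power. The range of $p$ is optimal in this class of manifolds, and the method also covers weakly coupled systems up to their Euclidean critical curve. The proof constructs exact positive solutions of the adjoint equation that are dominated by the self-similar hypergeometric solutions of Euclidean space, up to a ratio of volumes. This ratio cancels in the final integral inequality, which is treated by an ODE comparison.
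\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the Cauchy problem
\begin{equation}\label{eq:main}
\begin{cases}
u_{tt}-\Delta u=|u|^p, &(t,x)\in(0,T)\times M,\\
u(0,x)=\eps f(x),\quad u_t(0,x)=\eps g(x), &x\in M.
\end{cases}
\end{equation}
Here $M$ is a complete, connected, noncompact Riemannian manifold without boundary, $\Delta$ is its Laplace--Beltrami operator, $\eps>0$, and the data are real and compactly supported. The case of main interest is
\[
n=\dim M\ge2,\qquad \Ric\ge0,\qquad 1<p\le\pS(n),
\]
where the Strauss exponent $\pS(n)$ is the positive zero of
\begin{equation}\label{eq:gamma}
\gamma(n;p):=(n-1)p^2-(n+1)p-2 .
\end{equation}
We write $T_\eps$ for the supremum of the times $T$ for which \eqref{eq:main} has a solution.

On $\R^n$, the Strauss conjecture \cite{Strauss} asserts that $\pS(n)$ separates blow-up from small-data global existence. Blow-up for $p<\pS(n)$ is due to John \cite{John}, Glassey \cite{Glassey} and Sideris \cite{Sideris}. The critical power is treated in \cite{Schaeffer,YZ,Zhou}, and global existence for $\pS(n)<p\le\frac{n+3}{n-1}$ is proved in general dimension in \cite{GLS}. For nonnegative data one has
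\begin{equation}\label{eq:euclid}
T_\eps\le C\eps^{2p(p-1)/\gamma(n;p)}\quad\text{if }p<\pS(n),
\qquad
T_\eps\le\exp\bigl(C\eps^{-p(p-1)}\bigr)\quad\text{if }p=\pS(n);
\end{equation}
see \cite{ISW,TW,ZH}. Matching lower bounds are discussed in \cite{LS,Wang}.

On curved backgrounds, the results that reach the Strauss exponent rely on a precise description of the geometry at infinity. Wakasa and Yordanov \cite{WY} obtain critical blow-up for metrics on $\R^n$ that converge exponentially fast to the Euclidean one. Liu and Wang \cite{LW} allow in addition a radial long-range part. Damping and short-range potentials are considered in the recent work \cite{ITW}, and the existence theory on asymptotically flat backgrounds is developed in \cite{MW,Wang}. Negative curvature changes the picture: on simply connected manifolds with pinched negative sectional curvature, small solutions can be global for $p$ arbitrarily close to one \cite{SSW}.

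This suggests that nonnegative curvature should favor blow-up. For elliptic and parabolic equations, the Euclidean nonexistence ranges are indeed known to persist when $\Ric\ge0$; see \cite{GS,GrS,Zhang}. For the wave equation, the best result known to us on this class reaches only the exponent $\frac{n+1}{n-1}$ of Kato \cite{Kato}. It is contained in the work of Monticelli, Punzo and Squassina \cite{MPS}, which treats more general differential inequalities and does not require compact support. This leaves the gap $2<p\le1+\sqrt2$ in dimension three and $5/3<p\le2$ in dimension four.

Kato's exponent depends only on the volume of balls. The Strauss exponent also reflects the amplitude $t^{-(n-1)/2}$ of a wave in a shell of unit width behind its front, and there is no parametrix from which to read off this amplitude on a general manifold with $\Ric\ge0$. Such a manifold may have volume growth much slower than $R^n$. Even with Euclidean volume growth, it may have several tangent cones at infinity \cite{Perelman} or infinite topological type \cite{Menguy}.

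Our purpose is to close this gap. Theorem~\ref{thm:main} shows that the blow-up half of the Strauss conjecture, with the critical case and both bounds in \eqref{eq:euclid}, holds on every complete noncompact manifold with $\Ric\ge0$. Theorem~\ref{thm:system} does the same for the weakly coupled system of \cite{DGM}. Table~\ref{tab} shows the resulting picture. Its last line explains why the range cannot be enlarged, and why the existence half of the conjecture has no counterpart for the whole class.

\begin{table}[ht]
\centering
\begin{tabular}{ll}
\hline
Range of $p$ & Small nonnegative data, $\Ric\ge0$\\
\hline
$1<p\le\frac{n+1}{n-1}$ & blow-up on every $M$ \cite{Kato,MPS}\\[2pt]
$\frac{n+1}{n-1}<p\le\pS(n)$ & blow-up on every $M$ (Theorem~\ref{thm:main})\\[2pt]
$p$ slightly above $\pS(n)$ & global existence on $\R^n$, blow-up on $\R^{n-1}\times\mathbb S^1$\\
\hline
\end{tabular}
\medskip
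\caption{The three ranges of exponents.}\label{tab}
\end{table}

The strategy is taken from Marcon, Nunes do Nascimento and Santos \cite{MNS}, who treat a critical Tricomi equation on $\R^n$. They pair the equation with a positive self-similar solution of the adjoint problem, given by a hypergeometric function whose time derivative fails to lie in $L^{p'}$ only by a logarithm. A lower bound for the nonlinear term and an ODE comparison then give blow-up. This scheme descends from \cite{Zhou,ZH}. We also use the exponential test functions of \cite{YZ}, the idea of superposing them from \cite{WY}, and the cutoff technique of \cite{IS,ISW}.

A manifold has no dilations. If the self-similar solution is transplanted by means of the distance function, it satisfies only a differential inequality, which cannot be tested against a solution that changes sign. We therefore use it as a \emph{majorant} for exact solutions. Let $\Theta(R)$ be the volume of the ball $B_R$ about a point $o$, divided by $R^n$. The main new step, Proposition~\ref{prop:eigen}, gives a positive solution of $\Delta\varphi=\lambda^2\varphi$ on $B_R$, equal to one at $o$, that is at most $C\Theta(1/\lambda)/\Theta(R)$ times the radial Euclidean solution. This factor is unbounded when the volume growth is not Euclidean. However, the smaller volume in H\"older's inequality compensates for it exactly, and the resulting inequalities contain no geometric quantity other than the dimension.

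Section~\ref{sec:results} contains the hypotheses and the statements. Section~\ref{sec:identity} derives the identity that links the equation to adjoint solutions, and Section~\ref{sec:adjoint} constructs these solutions. The critical inequality is obtained in Section~\ref{sec:critical} and the ODE lemma in Section~\ref{sec:ode}. The theorems are proved in Section~\ref{sec:proof}.

\section{Notation and main results}\label{sec:results}

The proof uses only two consequences of the curvature assumption, which we isolate as hypotheses. The following conventions are in force from now on.

\begin{enumerate}[label=(D\arabic*),leftmargin=*]
\item (Geometry) We fix $o\in M$ and put $r(x):=d(o,x)$ and $B_R:=B(o,R)$. The Riemannian measure is written $\dd x$, the measure of a set $E$ is $|E|$, and $V(R):=|B_R|$. The heat kernel of $M$ is $\mathsf p_s(x,y)$.

\item (Hypotheses) There are a real number $N\ge n$ and a continuous integrable function $h\colon[0,\infty)\to[0,\infty)$ such that, away from $o$ and its cut locus,
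\begin{equation}\tag{H1}\label{H1}
\Delta r\le\frac{N-1}{r}+h(r).
\end{equation}
There is $A\ge1$ such that, for all $s>0$ and $x,y\in M$,
\begin{equation}\tag{H2}\label{H2}
\frac{e^{-Ad(x,y)^2/s}}{A\,|B(x,\sqrt s)|}\le\mathsf p_s(x,y)\le\frac{A\,e^{-d(x,y)^2/(As)}}{|B(x,\sqrt s)|}.
\end{equation}
We set $\Theta(R):=V(R)/R^N$.

\item (Exponents) For $p,q>1$ we put $q':=q/(q-1)$ and
\[
a_q:=\frac{N-1}2+\frac1q,\qquad
\Lambda(p,q):=\frac{2(p+1)}{pq-1}-a_q=\frac{p+2+q^{-1}}{pq-1}-\frac{N-1}{2}.
\]
In particular,
\[
\Lambda(p,p)=\frac2{p-1}-a_p=-\frac{\gamma(N;p)}{2p(p-1)},
\]
so that $\Lambda(p,p)\ge0$ exactly when $p\le\pS(N)$.

\item (Constants) Unless more is indicated, the positive constants $c,C$ depend only on $N$, $\|h\|_{L^1}$, $A$ and the exponents $p,q$. We write $X\asymp Y$ when $cY\le X\le CY$.
\end{enumerate}

\begin{remark}\label{rem:examples}
If $\Ric\ge0$, then \eqref{H1} holds with $N=n$ and $h=0$ by the Laplacian comparison theorem, and \eqref{H2} holds with $A=A(n)$ by the theorem of Li and Yau \cite{LY}.

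More generally, let $\Ric\ge-(n-1)K(r)$, where $K\ge0$ is continuous and $\int_0^\infty rK\dd r<\infty$. Let $j''=Kj$, $j(0)=0$ and $j'(0)=1$. Then $\Delta r\le(n-1)j'/j$ by \cite[Chapter~2]{PRS}, and $j/r$ is nondecreasing and bounded. Hence \eqref{H1} holds with $N=n$ and $h=(n-1)(\log(j/r))'$. Hypothesis \eqref{H2} is stable under bi-Lipschitz changes of the metric \cite[Chapter~5]{SC}. Thus both hypotheses survive, for example, an arbitrary change of the metric on a compact set.
\end{remark}

\begin{definition}[Weak solution with finite speed of propagation]\label{def:sol}
Fix $R_0>0$. Let $T_*\in(0,\infty]$, $u_0,u_1\in L^1(M)$ and $u,F\in L^1_\loc([0,T_*)\times M)$. We say that $u$ solves $u_{tt}-\Delta u=F$ on $[0,T_*)$ with data $(u_0,u_1)$ if:
\begin{enumerate}[label=(\roman*)]
\item $u_0,u_1$ vanish a.e.\ in $\{r>R_0\}$, and $u,F$ vanish a.e.\ in $\{r>R_0+t\}$;
\item for every $\psi\in C_c^\infty([0,T_*)\times M)$,
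\begin{equation}\label{eq:weak}
\iint u\,(\psi_{tt}-\Delta\psi)\dd x\dd t=\iint F\psi\dd x\dd t+\int_M\bigl(u_1\psi(0,\cdot)-u_0\psi_t(0,\cdot)\bigr)\dd x .
\end{equation}
\end{enumerate}
A solution of \eqref{eq:main} is such a function with $F=|u|^p$ and $(u_0,u_1)=\eps(f,g)$. The radius $R_0$ does not depend on $\eps$.
\end{definition}

For the lifespan estimates we assume that
\begin{equation}\label{eq:data}
\int_Mg\dd x>0,\qquad\text{or}\qquad f,g\ge0\ \text{ and }\ (f,g)\ne(0,0).
\end{equation}

\begin{theorem}[Blow-up and lifespan]\label{thm:main}
Let $\Ric\ge0$ and $N=n$ or, more generally, assume \eqref{H1} and \eqref{H2}. Let $1<p\le\pS(N)$, and let $f,g\in L^1(M)$ vanish for $r>R_0$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For any $\eps>0$, a solution of \eqref{eq:main} on $[0,\infty)$ must satisfy
\begin{equation}\label{eq:necessary}
\int_0^\infty\!\!\int_M|u|^p\dd x\dd t\le-\eps\int_Mg\dd x .
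\end{equation}
In particular, there is no global solution if $\int_Mg\dd x\ge0$ and $(f,g)\ne(0,0)$.
\item If \eqref{eq:data} holds, there is $C>0$, depending also on $M,f,g,R_0$ but not on $\eps$, such that for $0<\eps\le1$
\begin{equation}\label{eq:lifespan}
T_\eps\le
\begin{cases}
C\eps^{2p(p-1)/\gamma(N;p)},& p<\pS(N),\\[2pt]
\exp\bigl(C\eps^{-p(p-1)}\bigr),& p=\pS(N).
\end{cases}
\end{equation}
\end{enumerate}
\end{theorem}

\begin{remark}\label{rem:uniform}
For $\Ric\ge0$ and $f,g\ge0$, the bound is uniform in the manifold. Put
\[
\mathfrak m:=R_0^{2/(p-1)}\,\frac{\eps}{V(R_0)}\int_M(f+R_0g)\dd x .
\]
If $0<\mathfrak m\le1$, the proof gives \eqref{eq:lifespan} with $T_\eps/R_0$ in place of $T_\eps$, with $\mathfrak m$ in place of $\eps$, and with $C=C(n,p)$.
\end{remark}

The second result concerns the system
\begin{equation}\label{eq:system}
u_{tt}-\Delta u=|v|^p,\qquad v_{tt}-\Delta v=|u|^q,
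\end{equation}
with data $\eps(f_1,g_1)$ for $u$ and $\eps(f_2,g_2)$ for $v$. Each equation is understood as in Definition~\ref{def:sol}. On $\R^n$, blow-up is known when $\max\{\Lambda(p,q),\Lambda(q,p)\}\ge0$ with $N=n$; see \cite{DGM,ISW,KTW}. By symmetry it suffices to consider $\Lambda(p,q)\ge0$.

\begin{theorem}[Weakly coupled systems]\label{thm:system}
Let $M$ be as in Theorem~\ref{thm:main}, let $p,q>1$ satisfy $\Lambda(p,q)\ge0$, and let both pairs $(f_i,g_i)$ satisfy \eqref{eq:data}. Then the lifespan $T_\eps$ of \eqref{eq:system} is finite for every $\eps>0$. For $0<\eps\le1$, with $C$ independent of $\eps$,
\[
T_\eps\le C\eps^{-1/\Lambda(p,q)}\quad\text{if }\Lambda(p,q)>0,\qquad
T_\eps\le\exp\bigl(C\eps^{-q(pq-1)}\bigr)\quad\text{if }\Lambda(p,q)=0 .
\]
\end{theorem}

When $\int_Mg\dd x<0$, we do not decide whether a solution of \eqref{eq:main} can be global forward in time. The sign condition disappears, however, if both directions of time are considered.

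\begin{corollary}[A Liouville theorem]
Let $M$ and $p$ be as in Theorem~\ref{thm:main}. Suppose that $u\in C^1(\R;L^1(M))\cap L^p_\loc(\R\times M)$ solves $u_{tt}-\Delta u=|u|^p$ in the sense of distributions and vanishes for $r>R_0+|t|$. Then $u=0$.
\end{corollary}

\begin{proof}
Put $f=u(0)$ and $g=u_t(0)$. The functions $u(\pm t,x)$, $t\ge0$, are global solutions of \eqref{eq:main} with $\eps=1$ and data $(f,\pm g)$. Adding the two inequalities \eqref{eq:necessary} gives $\int_\R\int_M|u|^p\dd x\dd t\le0$.
\end{proof}

\section{A truncated adjoint identity}\label{sec:identity}

This section shows how a solution of the homogeneous adjoint equation yields a lower bound for an averaged norm of $u$. The wave operator is formally self-adjoint, so the adjoint equation is $\Psi_{tt}=\Delta\Psi$.

We first normalize the problem. Multiply the metric by $R_0^{-2}$ and replace $u$ by $R_0^{2/(p-1)}u(R_0t,x)$. For \eqref{eq:system}, use the factors $R_0^{2(p+1)/(pq-1)}$ for $u$ and $R_0^{2(q+1)/(pq-1)}$ for $v$. Then divide the measure by the volume of the new unit ball, and multiply the heat kernel by the same number. The equations and the constants $N$, $\|h\|_{L^1}$, $A$ are unchanged. Thus we may assume
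\[
R_0=1,\qquad V(1)=1 .
\]

Choose a smooth nonincreasing function $\eta_0$ on $[0,\infty)$, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. Put $\eta:=\eta_0^k$, where $k$ is a fixed integer with $k\ge2\max\{p',q'\}$, and put $\eta^*:=\eta\mathbf 1_{[1/2,1]}$. Since $k-2\ge k/q$,
\begin{equation}\label{eq:eta}
|\eta'|+|\eta''|\le C(\eta^*)^{1/q},
\end{equation}
and the same holds with $p$ in place of $q$. For $2\le T<T_*$ we define
\[
Q_T:=\{(t,x):T/2\le t\le T,\ r(x)\le1+t\}\subset[T/2,T]\times B_{2T}
\]
and the averages
\begin{equation}\label{eq:averages}
\cM[F](T):=\frac1{TV(T)}\iint F\,\eta^*(t/T)\dd x\dd t,
\qquad
\cN_q[u](T):=\bigl(\cM[|u|^q](T)\bigr)^{1/q}.
\end{equation}
Both are continuous in $T$.

\begin{lemma}\label{lem:identity}
Let $u\in L^q_\loc([0,T_*)\times M)$ solve $u_{tt}-\Delta u=F$ with data $(u_0,u_1)$, and let $2\le T<T_*$. Suppose that $\Psi\in C^\infty([0,\infty)\times B_{16T})$ satisfies $\Psi_{tt}=\Delta\Psi$, and set
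\[
W_T(\Psi):=\int_M\bigl(u_1\Psi(0,\cdot)-u_0\Psi_t(0,\cdot)\bigr)\dd x+\iint F\,\Psi\,\eta(t/T)\dd x\dd t .
\]
Then
\begin{equation}\label{eq:identity}
W_T(\Psi)=\iint_{Q_T}u\,\bigl(T^{-2}\eta''(t/T)\Psi+2T^{-1}\eta'(t/T)\Psi_t\bigr)\dd x\dd t,
\end{equation}
and consequently
\begin{equation}\label{eq:basic}
W_T(\Psi)\le CT^{-2}\bigl(TV(T)\bigr)^{1/q}\,\cN_q[u](T)\,\bigl\||\Psi|+T|\Psi_t|\bigr\|_{L^{q'}(Q_T)} .
\end{equation}
\end{lemma}

\begin{proof}
Closed balls are compact, so there is $\chi\in C_c^\infty(B_{16T})$ equal to one on $B_{3T}$. Insert $\psi=\eta(t/T)\chi\Psi$ in \eqref{eq:weak}. For $t\le T$, the data, $u$ and $F$ vanish outside $B_{2T}$, so $\chi$ may be replaced by one in every integral. This gives \eqref{eq:identity}. Estimate \eqref{eq:basic} follows from \eqref{eq:eta} and H\"older's inequality.
\end{proof}

\section{Positive adjoint functions with a self-similar majorant}\label{sec:adjoint}

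We now construct the functions to which Lemma~\ref{lem:identity} is applied. After some geometric preliminaries, we build positive eigenfunctions of $\Delta$ on large balls and then superpose them.

We use the following published facts; see \cite{Grigoryan} and \cite[Chapter~5]{SC}. Hypothesis \eqref{H2} implies the doubling property $|B(x,2R)|\le C|B(x,R)|$ for all balls. It also implies the parabolic Harnack inequality: every positive solution $w$ of $w_s=\Delta w$ in $(0,4\rho^2)\times B(x,2\rho)$ satisfies
\[
\sup_{(\rho^2,2\rho^2)\times B(x,\rho)}w\le C\inf_{(3\rho^2,4\rho^2)\times B(x,\rho)}w .
\]
Finally, for some $\alpha\in(0,1]$ it implies the H\"older estimate
\[
|w(s,y)-w(s,z)|\le C\bigl(d(y,z)/\rho\bigr)^\alpha\sup w,\qquad \rho^2<s<3\rho^2,\quad y,z\in B(x,\rho),
\]
where the supremum is taken over the whole cylinder.

We work in geodesic polar coordinates $(r,\xi)$ at $o$. Let $r_{\rm c}(\xi)$ be the distance to the cut locus in the direction $\xi$, and let $J(r,\xi)$ be the density of the measure. Then $\partial_r\log J=\Delta r$ for $r<r_{\rm c}(\xi)$, and $V(R)=\int_0^RS(r)\dd r$, where
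\[
S(r):=\int_{\{\xi:\,r_{\rm c}(\xi)>r\}}J(r,\xi)\dd\xi .
\]
The model density is
\[
\omega(r):=r^{N-1}\exp\Bigl(\int_0^rh\Bigr)\asymp r^{N-1},
\]
so that \eqref{H1} reads $\Delta r\le\omega'/\omega$.

\begin{lemma}[Volumes and low frequencies]\label{lem:geometry}
\leavevmode
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $0<R\le R'\le16R$, then $V(R')\asymp V(R)$ and $\Theta(R')\asymp\Theta(R)$.
\item For every $R>0$, one has $S(R)\ge cV(R)/R$.
\item Let $\lambda>0$, and let $\varphi>0$ solve $\Delta\varphi=\lambda^2\varphi$ in $B_{4/\lambda}$ with $\varphi(o)=1$. Then
\[
c\le\varphi(x)\le C,\qquad|\varphi(x)-1|\le C(\lambda r(x))^\alpha\qquad\text{for }r(x)\le1/\lambda .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is the doubling property.

For (b), hypothesis \eqref{H1} shows that $J(r,\xi)/\omega(r)$ is nonincreasing on $(0,r_{\rm c}(\xi))$. Hence $S/\omega$ is nonincreasing, and $S(s)\le CS(R)$ for $R\le s\le3R$. Since $M$ is complete, connected and noncompact, there is a point $z$ with $r(z)=2R$. We have $B_R\subset B(z,3R)$ and $B(z,R)\subset\{R<r<3R\}$. By doubling,
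\[
V(R)\le C|B(z,R)|\le C\int_R^{3R}S(s)\dd s\le CRS(R).
\]

For (c), the function $e^{\lambda^2s}\varphi(x)$ solves the heat equation. The Harnack inequality with $\rho=2/\lambda$ gives $\varphi\asymp1$ on $B_{2/\lambda}$. The H\"older estimate with $\rho=1/\lambda$ gives the second bound.
\end{proof}

The radial solution of $\Delta\phi=\phi$ in Euclidean dimension $N$, normalized by $\phi(0)=1$, is
\begin{equation}\label{eq:phi}
\phi(s):=\sum_{j=0}^\infty\frac{(s^2/4)^j}{j!\,(N/2)_j}=c_N\int_{-1}^1e^{s\sigma}(1-\sigma^2)^{\frac{N-3}2}\dd\sigma\asymp e^s(1+s)^{-\frac{N-1}2},\qquad s\ge0 .
\end{equation}
The series shows that $\phi$ is increasing, and the integral shows that $\log\phi$ is convex. The next lemma says that $h$ changes the radial solutions only by bounded factors, uniformly in the frequency.

\begin{lemma}[Radial profiles]\label{lem:profiles}
For each $\lambda>0$, the equation $(\omega y')'=\lambda^2\omega y$ has an increasing solution $\phi_\lambda\in C^1([0,\infty))$ and a decreasing solution $k_\lambda$ on $(0,\infty)$ such that
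\[
\phi_\lambda(r)\asymp\phi(\lambda r)\quad(r\ge0),\qquad
k_\lambda(r)\asymp e^{-\lambda r}(\lambda r)^{-\frac{N-1}2}\quad(r\ge1/\lambda).
\]
\end{lemma}

\begin{proof}
Define $\phi_\lambda$ by the Volterra equation
\[
\phi_\lambda(r)=1+\lambda^2\int_0^r\frac1{\omega(s)}\int_0^s\omega(\sigma)\phi_\lambda(\sigma)\dd\sigma\dd s .
\]
It is positive and increasing, and $\phi_\lambda'(0)=0$. Let $z$ and $z_0$ be the logarithmic derivatives of $\phi_\lambda(r)$ and $\phi(\lambda r)$. Subtracting their Riccati equations, we find that $D:=z_0-z$ satisfies
\[
D'+\Bigl(z_0+z+\frac{N-1}r\Bigr)D=hz\ge0,\qquad D(0)=0 .
\]
Thus $D\ge0$, and therefore $D'+z_0D\le hz_0$. Since $z_0$ is nondecreasing,
\[
D(r)\le\int_0^rh(s)z_0(s)e^{-z_0(s)(r-s)}\dd s,\qquad\text{so that}\qquad\int_0^\infty D\dd r\le\|h\|_{L^1}.
\]
As $\log(\phi(\lambda r)/\phi_\lambda(r))=\int_0^rD$, the first estimate follows.

A second solution is
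\[
k_\lambda(r):=\lambda^{2-N}\phi_\lambda(r)\int_r^\infty\frac{\dd s}{\omega(s)\phi_\lambda(s)^2}.
\]
For $s\ge1/\lambda$ we have $\omega\phi_\lambda^2\asymp\lambda^{1-N}e^{2\lambda s}$, which gives the second estimate. Finally, $k_\lambda$ is positive and tends to zero at infinity, while $\omega k_\lambda'$ is increasing. Hence $k_\lambda'<0$.
\end{proof}

The following proposition is the central step.

\begin{proposition}[Positive eigenfunctions]\label{prop:eigen}
Let $\lambda>0$ and $R\ge4/\lambda$. There is $\varphi_{\lambda,R}\in C^\infty(B_R)$ such that $\Delta\varphi_{\lambda,R}=\lambda^2\varphi_{\lambda,R}$, $\varphi_{\lambda,R}(o)=1$ and
\begin{equation}\label{eq:eigen}
0<\varphi_{\lambda,R}(x)\le C\,\frac{\Theta(1/\lambda)}{\Theta(R)}\,\phi(\lambda r(x)),\qquad x\in B_R .
\end{equation}
For fixed $R$, the map $\lambda\mapsto\varphi_{\lambda,R}$ is continuous with values in $C^\infty(B_R)$.
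\end{proposition}

\begin{proof}
\emph{Step 1: comparison across the cut locus.} For locally Lipschitz $w$ and compactly supported Lipschitz $\zeta\ge0$, write
\[
\mathcal E(w,\zeta):=\int_M\bigl(\langle\nabla w,\nabla\zeta\rangle+\lambda^2w\zeta\bigr)\dd x .
\]
Let $y=\phi_\lambda$, or let $y=k_\lambda$ and suppose that $\zeta$ vanishes near $o$. Integration by parts along each radial geodesic, up to the cut locus, gives
\[
\mathcal E(y(r),\zeta)=\int_{\{r_{\rm c}<\infty\}}(y'\zeta J)\big|_{r=r_{\rm c}(\xi)}\dd\xi+\int_My'(r)\Bigl(\frac{\omega'}{\omega}(r)-\Delta r\Bigr)\zeta\dd x .
\]
By \eqref{H1}, both terms have the sign of $y'$. Therefore
\begin{equation}\label{eq:barriers}
\mathcal E(\phi_\lambda(r),\zeta)\ge0,\qquad\mathcal E(k_\lambda(r),\zeta)\le0 .
\end{equation}

We use the maximum principle in the following form. Let $\Omega\subset M$ be open, and let $\mathcal E(w,\zeta)\le0$ for all such $\zeta$ supported in $\Omega$. If $\{x\in\Omega:w(x)\ge\delta\}$ is compact for every $\delta>0$, then $w\le0$ in $\Omega$. This follows by taking $\zeta=(w-\delta)_+$.

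\emph{Step 2: definition and upper bound.} Put
\[
G_\lambda(x,y):=\int_0^\infty e^{-\lambda^2s}\mathsf p_s(x,y)\dd s,\qquad
E(x):=\lambda^2\int_{\{r(y)>R\}}G_\lambda(x,y)\dd y .
\]
The heat kernel is positive and has integral at most one, so $0<E\le1$. In the sense of distributions, $(\lambda^2-\Delta)E=\lambda^2\mathbf 1_{\{r>R\}}$. Thus $E$ is smooth in $B_R$ and satisfies $\Delta E=\lambda^2E$ there. It depends continuously on $\lambda$ in $L^\infty(M)$, and hence in $C^\infty(B_R)$ by interior elliptic estimates.

Apply the maximum principle in $B_R$ to $w=E-\phi_\lambda(r)/\phi_\lambda(R)$. The required inequality follows from \eqref{eq:barriers}. The compactness condition holds because $w\le1-\phi_\lambda(r)/\phi_\lambda(R)$. We obtain
\begin{equation}\label{eq:E-upper}
E(x)\le\frac{\phi_\lambda(r(x))}{\phi_\lambda(R)},\qquad x\in B_R .
\end{equation}

\emph{Step 3: lower bound at the center.} Suppose that $r(y)=1/\lambda$. Integrating the lower bound in \eqref{H2} over $\frac12\lambda^{-2}\le s\le\lambda^{-2}$ gives $\lambda^2G_\lambda(o,y)\ge c/V(1/\lambda)$. Since $k_\lambda(1/\lambda)\le C$, there is a constant $c_1>0$ as in (D4) for which
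\[
w:=\frac{c_1k_\lambda(r)}{V(1/\lambda)}-\lambda^2G_\lambda(o,\cdot)
\]
is nonpositive on $\{r=1/\lambda\}$. The function $G_\lambda(o,\cdot)$ is a smooth positive solution of $\Delta G=\lambda^2G$ away from $o$, and $k_\lambda$ tends to zero at infinity. By \eqref{eq:barriers} and the maximum principle, $w\le0$ on $\{r>1/\lambda\}$. This comparison is in the spirit of Cheeger and Yau \cite{CY}. Starting it at the radius $1/\lambda$, and not at the pole, retains the factor $1/V(1/\lambda)$.

We integrate the inequality $w\le0$ over $\{R<r<R+1/\lambda\}$. By Lemmas~\ref{lem:geometry}(b) and~\ref{lem:profiles},
\[
E(o)\ge\frac{c_1}{V(1/\lambda)}\int_R^{R+1/\lambda}k_\lambda(s)S(s)\dd s
\ge c\,e^{-\lambda R}(\lambda R)^{-\frac{N-1}2}\,\frac{V(R)}{\lambda R\,V(1/\lambda)} .
\]
Since $\phi_\lambda(R)\ge ce^{\lambda R}(\lambda R)^{-(N-1)/2}$, it follows that
\begin{equation}\label{eq:E-lower}
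\phi_\lambda(R)E(o)\ge c\,\frac{V(R)}{(\lambda R)^NV(1/\lambda)}=c\,\frac{\Theta(R)}{\Theta(1/\lambda)} .
\end{equation}
By \eqref{eq:E-upper} and \eqref{eq:E-lower}, the function $\varphi_{\lambda,R}:=E/E(o)$ has all the stated properties.
\end{proof}

We turn to the self-similar majorant. For $b>0$ and $0\le r<\tau$, define
\begin{equation}\label{eq:Xi}
\Xi_b(\tau,r):=\int_0^\infty e^{-\lambda\tau}\phi(\lambda r)\lambda^{b-1}\dd\lambda
=\Gamma(b)\,\tau^{-b}\,{}_2F_1\Bigl(\frac b2,\frac{b+1}2;\frac N2;\frac{r^2}{\tau^2}\Bigr).
\end{equation}
The second expression follows by integrating the series in \eqref{eq:phi} term by term. These are the positive self-similar solutions of the Euclidean wave equation, and $\partial_\tau\Xi_b=-\Xi_{b+1}$. From \eqref{eq:phi} and the inequality $\lambda\tau\le(1+\lambda r)(1+\lambda(\tau-r))$ we get
\begin{equation}\label{eq:mode}
e^{-\lambda\tau}\phi(\lambda r)\le C(\lambda\tau)^{-\frac{N-1}2}e^{-\lambda(\tau-r)/2}.
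\end{equation}
We choose the homogeneity
\[
\beta:=\frac{N-1}2-\frac1q,\qquad\text{so that}\qquad\beta+1=\frac{N-1}2+\frac1{q'}>0,\qquad N+1-\beta=a_q+2 .
\]
Integrating \eqref{eq:mode} against $\lambda^\beta\dd\lambda$ gives
\begin{equation}\label{eq:borderline}
\Xi_{\beta+1}(\tau,r)\le C\tau^{-\frac{N-1}2}(\tau-r)^{-1/q'} .
\end{equation}
The $q'$-th power of the last factor is exactly at the threshold of integrability.

For $L\ge1$ and $T\ge2L$, we define on $[0,\infty)\times B_{16T}$
\begin{equation}\label{eq:adjoints}
\Psi^T:=e^{-t/L}\varphi_{1/L,16T},\qquad
\Phi^T:=\int_{1/(4T)}^{1/L}e^{-\lambda(t+2)}\varphi_{\lambda,16T}\,\frac{\lambda^{\beta-1}}{\Theta(1/\lambda)}\dd\lambda .
\end{equation}
Every frequency that occurs satisfies $16T\ge4/\lambda$. By Proposition~\ref{prop:eigen}, both functions are smooth positive solutions of the adjoint equation.

\begin{lemma}[Interior and borderline estimates]\label{lem:adjoint}
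Let $L\ge1$ and $T\ge2L$. If $L\le t\le T$ and $r(x)\le1+t$, then
\begin{equation}\label{eq:Phi-lower}
\Phi^T(t,x)\ge c\,\frac{t^{-\beta}}{\Theta(t)} .
\end{equation}
Moreover, with constants that may depend on $L$,
\begin{align}
\bigl\|\Psi^T+T|\Psi^T_t|\bigr\|_{L^{q'}(Q_T)}&\le C\,T^{\frac{N+3}2}V(T)^{-1/q},\label{eq:Psi-norm}\\
\bigl\|\Phi^T+T|\Phi^T_t|\bigr\|_{L^{q'}(Q_T)}&\le C\,T^{\frac{N+3}2}V(T)^{-1/q}(\log T)^{1/q'}.\label{eq:Phi-norm}
\end{align}
\end{lemma}

\begin{proof}
Put $\tau:=t+2$. If $L\le t\le T$, then $L\le\tau\le2T$ and $t\le\tau\le3t$. Hence the interval $[1/(2\tau),1/\tau]$ lies in the range of integration in \eqref{eq:adjoints}. For $\lambda$ in this interval we have $r(x)\le1/\lambda$, so Lemma~\ref{lem:geometry} gives $\varphi_{\lambda,16T}(x)\ge c$ and $\Theta(1/\lambda)\asymp\Theta(t)$. Keeping only this interval proves \eqref{eq:Phi-lower}.

On $Q_T$ we have $\tau\asymp T$ and $1\le\tau-r\le T+2$. Integrating first in $t$, we obtain for every measurable $H\ge0$
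\begin{equation}\label{eq:fubini}
\iint_{Q_T}H(\tau-r)\dd x\dd t\le CV(T)\int_1^{T+2}H(s)\dd s .
\end{equation}
By doubling and the normalization $V(1)=1$, the number $\Theta(L)$ is bounded in terms of $L$. Thus \eqref{eq:eigen} and \eqref{eq:mode} give, on $Q_T$,
\[
\Psi^T+T|\Psi^T_t|\le\frac{C\,T^{1-\frac{N-1}2}}{\Theta(T)}\,e^{-(\tau-r)/(2L)}=\frac{C\,T^{\frac{N+3}2}}{V(T)}\,e^{-(\tau-r)/(2L)} .
\]
Together with \eqref{eq:fubini}, this proves \eqref{eq:Psi-norm}.

Since $\lambda\ge1/(4T)$ in \eqref{eq:adjoints}, we have $\Phi^T\le4T|\Phi^T_t|$. When \eqref{eq:eigen} is inserted in the integral for $\Phi^T_t$, the factors $\Theta(1/\lambda)$ cancel. By \eqref{eq:Xi} and \eqref{eq:borderline}, it follows that on $Q_T$
\[
\Phi^T+T|\Phi^T_t|\le\frac{CT}{\Theta(T)}\,\Xi_{\beta+1}(\tau,r)\le\frac{C\,T^{\frac{N+3}2}}{V(T)}\,(\tau-r)^{-1/q'} .
\]
Now \eqref{eq:fubini} with $H(s)=1/s$ gives \eqref{eq:Phi-norm}.
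\end{proof}

\section{Critical integral inequality}\label{sec:critical}

We next combine Lemmas~\ref{lem:identity} and~\ref{lem:adjoint}. The argument is linear. Throughout this section, $u\in L^q_\loc([0,T_*)\times M)$ solves $u_{tt}-\Delta u=F$ with data $(u_0,u_1)$, and $F\ge0$. We extend $F$ by zero for $t\ge T_*$. The data enter only through the following condition.

\begin{definition}
A pair $(\kappa,L)$ with $\kappa>0$ and $L\ge1$ is \emph{admissible} for $u$ if, for all $0<\lambda\le1/L$ and $R\ge4/\lambda$,
\begin{equation}\label{eq:admissible}
I(\lambda,R):=\int_M(u_1+\lambda u_0)\varphi_{\lambda,R}\dd x+\int_0^L\!\!\int_MFe^{-\lambda t}\varphi_{\lambda,R}\dd x\dd t\ge\kappa\lambda L .
\end{equation}
\end{definition}

The integrals involve only points with $r\le1+L<R$, where $\varphi_{\lambda,R}$ is defined.

\begin{lemma}[Admissible pairs]\label{lem:admissible}
\leavevmode
\begin{enumerate}[label=\textup{(\alph*)}]
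\item If $u_0,u_1\ge0$ are not both zero, then $\bigl(c\int_M(u_0+u_1)\dd x,\,1\bigr)$ is admissible.
\item If $\mu:=\int_Mu_1\dd x+\int_0^{t_0}\!\int_MF\dd x\dd t>0$ for some $t_0\in[0,T_*)$, then $(\mu/2,L)$ is admissible for some $L$.
\item If $(u_0,u_1)=\eps(f,g)$ and \eqref{eq:data} holds, then $(\kappa_0\eps,L)$ is admissible, with $\kappa_0>0$ and $L$ independent of $\eps$ and $u$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\lambda\le1$, Lemma~\ref{lem:geometry}(c) gives $\varphi_{\lambda,R}\ge c$ on the support of the data. This proves (a).

For (b), take $L\ge1+t_0$ and discard the nonnegative integral over $t_0<t<L$. If $\lambda\le1/L$, $t\le t_0$ and $r\le1+t_0$, then Lemma~\ref{lem:geometry}(c) gives
\[
|e^{-\lambda t}\varphi_{\lambda,R}-1|+\lambda\varphi_{\lambda,R}\le C\Bigl(\frac{1+t_0}L\Bigr)^\alpha .
\]
Therefore
\[
I(\lambda,R)\ge\mu-C\Bigl(\frac{1+t_0}L\Bigr)^\alpha\Bigl(\|u_0\|_{L^1}+\|u_1\|_{L^1}+\int_0^{t_0}\!\!\int_MF\dd x\dd t\Bigr),
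\]
which is at least $\mu/2$ for large $L$.

For nonnegative data, (c) follows from (a). If $\int_Mg\dd x>0$, use the last display with $t_0=0$. Its right-hand side is proportional to $\eps$, so $L$ does not depend on $\eps$ or $u$.
\end{proof}

The volume function does not appear in the next estimates, apart from its role in the averages \eqref{eq:averages}.

\begin{proposition}[Lower bounds for the averaged norms]\label{prop:lower}
Let $(\kappa,L)$ be admissible for $u$. For $2L\le T<T_*$, with constants that may depend on $L$,
\begin{align}
T^{a_q}\cN_q[u](T)&\ge c\,\kappa,\label{eq:front}\\
\cN_q[u](T)&\ge c\,T^2\cM[F](T),\label{eq:local}\\
T^{a_q}\cN_q[u](T)&\ge c\,(\log T)^{-1/q'}\int_{2L}^T\rho^{a_q+2}\cM[F](\rho)\,\frac{\dd\rho}\rho .\label{eq:critical}
\end{align}
\end{proposition}

\begin{proof}
Note that $\eta(t/T)=1$ for $t\le L$, and that $-2+\frac1q+\frac{N+3}2=a_q$. Inserting \eqref{eq:Psi-norm} and \eqref{eq:Phi-norm} in \eqref{eq:basic}, we see that the powers of $V(T)$ cancel:
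\begin{equation}\label{eq:W-upper}
W_T(\Psi^T)\le CT^{a_q}\cN_q[u](T),\qquad
W_T(\Phi^T)\le C(\log T)^{1/q'}T^{a_q}\cN_q[u](T).
\end{equation}
Since $W_T(\Psi^T)\ge I(1/L,16T)\ge\kappa$, estimate \eqref{eq:front} follows.

Next let $\lambda\to0$ in \eqref{eq:admissible}, with $R=4/\lambda$. By Lemma~\ref{lem:geometry}(c),
\[
\int_Mu_1\dd x+\int_0^L\!\!\int_MF\dd x\dd t\ge0 .
\]
As $L\le T/2$, this implies $W_T(1)\ge TV(T)\cM[F](T)$. The set $Q_T$ has measure at most $CTV(T)$, so \eqref{eq:basic} gives $W_T(1)\le CT^{-1}V(T)\cN_q[u](T)$. This proves \eqref{eq:local}.

Finally, Fubini's theorem gives
\[
W_T(\Phi^T)=\int_{1/(4T)}^{1/L}e^{-2\lambda}I(\lambda,16T)\frac{\lambda^{\beta-1}}{\Theta(1/\lambda)}\dd\lambda+\int_L^T\!\!\int_MF\,\Phi^T\eta(t/T)\dd x\dd t .
\]
The first term is nonnegative by \eqref{eq:admissible}. Hence, by \eqref{eq:Phi-lower},
\begin{equation}\label{eq:W-lower}
W_T(\Phi^T)\ge c\int_L^T\!\!\int_MF\,\frac{t^{-\beta}}{\Theta(t)}\,\eta(t/T)\dd x\dd t .
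\end{equation}
Suppose that $2L\le\rho\le T$ and $\eta^*(t/\rho)\ne0$. Then $t\le\rho\le2t$, and in particular $t\ge L$. Also $\eta^*(t/\rho)\le\eta(t/T)$, because $\eta$ is nonincreasing. Therefore
\[
\int_{2L}^T\frac{\rho^{-\beta}}{\Theta(\rho)}\,\eta^*(t/\rho)\frac{\dd\rho}\rho\le C\,\frac{t^{-\beta}}{\Theta(t)}\,\eta(t/T)\,\mathbf 1_{\{t\ge L\}} .
\]
Multiply by $F$ and integrate in $(t,x)$. Since $\rho^{-\beta}\Theta(\rho)^{-1}\rho V(\rho)=\rho^{N+1-\beta}=\rho^{a_q+2}$, estimate \eqref{eq:W-lower} yields
\[
\int_{2L}^T\rho^{a_q+2}\cM[F](\rho)\frac{\dd\rho}\rho\le CW_T(\Phi^T).
\]
Combining this with \eqref{eq:W-upper} proves \eqref{eq:critical}.
\end{proof}

\section{A first-order ODE lemma}\label{sec:ode}

At the critical power, \eqref{eq:front} and \eqref{eq:critical} form a closed pair of inequalities in the variable $\log T$. The following lemma is a variant of those in \cite{IS,ISW}. It takes the place of the second-order comparison used in \cite{MNS,ZH}.

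\begin{lemma}\label{lem:ode}
Let $m,q>1$ and $c_0,\kappa>0$, and let $0<s_1<s_*\le\infty$. Suppose that $X$ is continuous on $[s_1,s_*)$ and satisfies
\[
X(s)\ge c_0\kappa,\qquad X(s)\ge c_0\,s^{-1/q'}\int_{s_1}^sX(\sigma)^m\dd\sigma .
\]
Then $s_*\le3\max\{s_1,\,C\kappa^{-q(m-1)}\}$, where $C$ depends only on $m$, $q$ and $c_0$.
\end{lemma}

\begin{proof}
Put $y(s):=\int_{s_1}^sX^m\dd\sigma$, and let $\ell\ge s_1$ satisfy $3\ell<s_*$. The first hypothesis gives $y(2\ell)\ge(c_0\kappa)^m\ell$. The second gives
\[
y'\ge c_0^m(3\ell)^{-m/q'}y^m\qquad\text{on }[2\ell,3\ell].
\]
Dividing by $y^m$ and integrating over this interval, we find
\[
y(2\ell)^{1-m}\ge(m-1)c_0^m(3\ell)^{-m/q'}\ell .
\]
The two bounds for $y(2\ell)$ imply $\kappa^{m(m-1)}\ell^{m/q}\le C$, that is, $\ell\le C\kappa^{-q(m-1)}$. This holds for every $\ell\in[s_1,s_*/3)$, which proves the lemma.
\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

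It remains to apply Proposition~\ref{prop:lower} with the nonlinear term as the source. Below the critical power, \eqref{eq:front} and \eqref{eq:local} suffice. At the critical power we use \eqref{eq:front}, \eqref{eq:critical} and Lemma~\ref{lem:ode}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Remark~\ref{rem:examples}, we may assume \eqref{H1} and \eqref{H2}. Let $u$ solve \eqref{eq:main} on $[0,T_*)$, and write $\Lambda=\Lambda(p,p)\ge0$. We claim that if $(\kappa,L)$ is admissible for $u$, then
\begin{equation}\label{eq:claim}
\begin{aligned}
T_*&\le\max\{2L,\,C\kappa^{-1/\Lambda}\}&&\text{if }\Lambda>0,\\
\log T_*&\le3\max\{\log(2L),\,C\kappa^{-p(p-1)}\}&&\text{if }\Lambda=0,
\end{aligned}
\end{equation}
where $C$ may depend on $L$.

We may assume $T_*>2L$. Apply Proposition~\ref{prop:lower} with $q=p$ and $F=|u|^p$, so that $\cM[F]=\cN_p[u]^p$. By \eqref{eq:local}, we have $\cN_p[u](T)\le CT^{-2/(p-1)}$. Together with \eqref{eq:front}, this gives
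\[
c\kappa\le T^{a_p}\cN_p[u](T)\le CT^{-\Lambda},\qquad2L\le T<T_*,
\]
which proves the first line of \eqref{eq:claim}.

If $\Lambda=0$, then $a_p+2=pa_p$. Put $X(s):=e^{a_ps}\cN_p[u](e^s)$. Estimates \eqref{eq:front} and \eqref{eq:critical} become
\[
X(s)\ge c\kappa,\qquad X(s)\ge c\,s^{-1/p'}\int_{\log(2L)}^sX(\sigma)^p\dd\sigma
\]
for $\log(2L)\le s<\log T_*$. Lemma~\ref{lem:ode} with $m=q=p$ gives the second line of \eqref{eq:claim}.

To prove (i), suppose that $T_*=\infty$ and that \eqref{eq:necessary} fails. Then Lemma~\ref{lem:admissible}(b) applies with some finite $t_0$. By \eqref{eq:claim}, $T_*$ is finite, a contradiction. If in addition $\int_Mg\dd x\ge0$, then \eqref{eq:necessary} forces $u=0$. Since $\psi(0,\cdot)$ and $\psi_t(0,\cdot)$ are arbitrary in \eqref{eq:weak}, it follows that $f=g=0$.

To prove (ii), insert the pair $(\kappa_0\eps,L)$ of Lemma~\ref{lem:admissible}(c) in \eqref{eq:claim}. The resulting bound holds for every solution, and therefore for $T_\eps$. For $\eps\le1$, the terms $2L$ and $\log(2L)$ are absorbed by enlarging $C$. This gives \eqref{eq:lifespan}. In the situation of Remark~\ref{rem:uniform}, Lemma~\ref{lem:admissible}(a) provides the pair $(c\,\mathfrak m,1)$ for the normalized problem, and all constants depend only on $n$ and $p$.
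\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:system}]
Let $(u,v)$ solve \eqref{eq:system} on $[0,T_*)$. By Lemma~\ref{lem:admissible}(c), there are admissible pairs $(\kappa_1\eps,L_1)$ for $u$ and $(\kappa_2\eps,L_2)$ for $v$. Put $T_1:=2\max\{L_1,L_2\}$. We may assume $T_*>T_1$, and we consider $T_1\le T<T_*$. Constants may now depend on the profiles $(f_i,g_i)$.

Estimate \eqref{eq:local} for $v$, with the exponent $p$ and the source $|u|^q$, gives
\begin{equation}\label{eq:coupling}
\cM[|v|^p](T)=\cN_p[v](T)^p\ge c\,T^{2p}\cN_q[u](T)^{pq}.
\end{equation}
Inserting this in \eqref{eq:local} for $u$, we obtain $\cN_q[u](T)\le CT^{-2(p+1)/(pq-1)}$. Hence, by \eqref{eq:front},
\[
c\eps\le T^{a_q}\cN_q[u](T)\le CT^{-\Lambda(p,q)} .
\]
If $\Lambda(p,q)>0$, it follows that $T_*\le\max\{T_1,\,C\eps^{-1/\Lambda(p,q)}\}$.

If $\Lambda(p,q)=0$, then $a_q+2+2p=pq\,a_q$. Put $X(s):=e^{a_qs}\cN_q[u](e^s)$. Estimates \eqref{eq:front}, \eqref{eq:critical} and \eqref{eq:coupling} give
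\[
X(s)\ge c\eps,\qquad X(s)\ge c\,s^{-1/q'}\int_{\log T_1}^sX(\sigma)^{pq}\dd\sigma .
\]
Lemma~\ref{lem:ode} with $m=pq$ yields $\log T_*\le3\max\{\log T_1,\,C\eps^{-q(pq-1)}\}$.

In both cases the bound is finite for every $\eps>0$ and does not depend on the solution. For $\eps\le1$ it takes the stated form.
\end{proof}

\end{document}
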